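# Streaming Complexity of Depth-First Search: Two Passes Suffice

Claude

*Autonomous unpublished manuscript*

## Abstract

A semi-streaming algorithm reads the edges of an $n$-node graph in a few sequential passes and uses $\tilde O(n)$ bits of memory. We study how many passes are needed to compute a depth-first search (DFS) tree of an undirected graph. The best published upper bound we know of is $\tilde O(\sqrt n)$, and in the insertion-only model no lower bound beyond one pass is known. Our results are as follows.

**DFS Trees:** In the insertion-only model, a DFS tree with any prescribed root can be computed deterministically in **two passes** using $\tilde O(n)$ space. This determines the pass complexity to within one pass.

**DFS Certificates:** Every graph has a summary of $\tilde O(n)$ bits from which a DFS tree can be recovered after any set of further edges is added. Hence the one-way communication complexity of DFS is $\tilde O(n)$.

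**Turnstile Streams:** The first result cannot be extended to streams with deletions, where a known lower bound for matchings implies that $\Omega(\log\log n)$ passes are necessary.

## 1 Introduction

Depth-first search underlies the classical algorithms for biconnectivity, planarity and $st$-numbering. A *DFS tree* of a connected undirected graph is a rooted spanning tree in which the ends of every edge of the graph are ancestor and descendant. The usual way of finding one is highly adaptive, which makes DFS a test case for restricted models of computation.

In the *semi-streaming* model [12], the edges of a simple graph $G$ arrive in arbitrary order and the algorithm has $\tilde O(n)=O(n\,\mathrm{polylog}\,n)$ bits. The stream is *turnstile* if edges can also be deleted, and *insertion-only* otherwise. Khan and Mehta [15] computed DFS trees in $O(n/\mathrm{polylog}\,n)$ passes. Chang, Farach-Colton, Hsu and Tsai [8] reduced this to $\tilde O(\sqrt n)$ by implementing the parallel algorithm of Aggarwal and Anderson [1]. They left open the gap between this bound and the trivial lower bound of one pass. Recently, Cheung, Tsai and Yen [9] gave a one-pass insertion-only algorithm with $O(n^{3/2}\log n)$ bits.

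**DFS Trees:** We close the gap in the insertion-only model, up to one pass.

**Theorem 1.** *In the insertion-only model, there is a deterministic algorithm that computes a DFS tree of any $n$-node connected simple undirected graph, with any prescribed root, in two passes using $\tilde O(n)$ space.*

The theorem concerns passes and space only. The polylogarithmic factor is very large, and we do not bound the running time. Objects whose existence we prove are found by exhaustive search over $\tilde O(n)$-bit descriptions.

**DFS Certificates:** The algorithm produces an analogue for DFS of the strong connectivity certificates of Eppstein et al. [11]. The data structure of Baswana et al. [3] also reports a DFS tree after a batch of insertions, but it stores the whole graph.

**Theorem 2.** *For any $n$-node simple graph $G$, two passes and $\tilde O(n)$ space suffice to compute a summary with the following property. Given the summary, any graph $G'$ such that $G\cup G'$ is connected, and any root, one can compute a DFS tree of $G\cup G'$.*

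Theorem 1 is the case where $G'$ has no edges. Theorem 2 also shows that a two-party one-way reduction cannot rule out a one-pass semi-streaming algorithm.

**Turnstile Streams:** Assadi et al. [2] proved that $O(1)$-approximate maximum matching needs $\Omega(\log\log n)$ semi-streaming passes in the turnstile model. A reduction like the one in [9] transfers this bound to DFS.

**Corollary 3.** *In semi-streaming space, a DFS tree with a prescribed root takes at most two passes in the insertion-only model and $\Omega(\log\log n)$ passes in the turnstile model.*

### 1.1 Technical Overview

**Units.** Suppose that a set of nodes has a Hamiltonian path starting at each of its nodes, and that each such path ends with one of two fixed paths $F_1,F_2$. A search that enters the set can traverse all of it at once. A node with neighbors on both $F_1$ and $F_2$ then needs only its last neighbor on each. Cheung, Tsai and Yen [9] use disjoint ladders in a similar way, and they pay for every pair of a node and a ladder. To reach near-linear space, we glue many dense subgraphs into *units*, so that each node has to deal with only polylogarithmically many units.

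**The first pass.** Whenever our buffer becomes dense, we extract a bipartite expander from it. These expanders may overlap, and we group them into highly connected components in the sense of Benczúr and Karger [4]. A rank argument bounds the overlap.

**Imbalance.** The main obstacle is that a path alternates between the two sides of a bipartite graph. Gluing unbalances the expanders, so some nodes must be left out, and these nodes may have many unstored edges. The first pass therefore distinguishes two kinds of nodes, in the spirit of the low-degree hierarchy of Duan and Pettie [10]. *Sturdy* nodes lie in so many expanders that any imbalance among them can be passed on, so they are never left out. Apart from a few exceptions, the remaining nodes are needed only for edges inside their own unit.

**The second pass.** The nodes that might be left out are matched greedily. Each matched edge becomes part of the traversal and reduces the imbalance. The unmatched nodes span no edges.

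Our expander lemmas use known methods. Regularization and absorbers for pairs of nodes appear in Chakraborti et al. [7], and absorption through a template is due to Montgomery [17]. Closely related spanning and connecting results are due to Letzter, Methuku and Sudakov [16] and to Bradač and Janzer [6]. We prove the versions that we need.

### 1.2 Paper Organization

Section 2 contains the expander lemmas, and Section 3 describes the first pass. Section 4 builds the units from the stored data. Section 5 describes the second pass and proves the results stated above.

## 2 Paths in Expanders

In this section, we show that every dense graph contains an expander that can be partitioned into paths with prescribed ends. Throughout, $n$ is sufficiently large, logarithms are in base 2, and
$$\ell=\lceil\log n\rceil^4,\qquad \gamma=1/(32\log^2 n).$$
"W.h.p." means with probability $1-n^{-c}$ for as large a constant $c$ as needed. Randomness is used only to prove existence.

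Let $Y$ be a bipartite graph with at most $n$ nodes. A set $X\subseteq V(Y)$ is *$(D,\varepsilon)$-expanding* if

- every node of $Y$ has $(1\pm\varepsilon)D$ neighbors in $X$, and
- the biadjacency matrix of $Y[X]$ has second singular value at most $(1-\gamma+\sqrt\varepsilon)D$.

A multiset $S$ is *$\rho$-sparse* (at scale $D$) if every node of $Y$ has at most $\rho D$ neighbors in $S$. We always have $\varepsilon,\rho=O(\ell^{-2})$ and $D\ge\ell^{10}$. Thus the random walk on $Y[X]$ has second eigenvalue at most $1-\gamma/2$. By Cheeger's inequality, its conductance is at least $\gamma/4$.

**Lemma 4.** *Let $X$ be $(D,\varepsilon)$-expanding.*

*(a) If $X\triangle X'$ is $\rho$-sparse, then $X'$ is $(D,O(\varepsilon+\rho))$-expanding.*

*(b) If each node of $X$ is kept independently with probability $p$, then w.h.p. the kept set is $(pD,O(\varepsilon+\sqrt{\log n/(pD)}))$-expanding.*

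*Proof.* (a) Deleting rows and columns does not increase singular values. The added rows form a matrix with row sums at most $2D$ and column sums at most $\rho D$, so its norm is at most $\sqrt{2\rho}\,D$. The added columns are symmetric.

(b) The degrees follow from a Chernoff bound. Let $N$ be a matrix with $\|N\|\le2$. Keep row $N_i$ with probability $p_i$ and multiply it by $p_i^{-1/2}$. Suppose that $\|N_i\|^2/p_i\le\nu\le1/\log n$ for all $i$. By the matrix Bernstein inequality [21], w.h.p. $N^\top N$ changes by $O(\sqrt{\nu\log n})$ in norm, and hence so does each squared singular value. Apply this to the biadjacency matrix divided by $D$, first for rows and then for columns, with $\nu=O(1/(pD))$. ∎

**Lemma 5.** *Let $d\ge\ell^{30}$. Every graph with at most $n$ nodes and average degree at least $d^3$ has a bipartite subgraph $Y$ in which $V(Y)$ is $(d,O(\sqrt{\log n/d}))$-expanding.*

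*Proof.* Pyber [19] proved that an $N$-node graph with at least $32k^2N\log N$ edges has a $k$-regular subgraph. So there is a $k$-regular bipartite subgraph with $k=16d$. Among its induced subgraphs, choose $Z$ to maximize
$$\psi=\frac{e(Z)}{|Z|(\log n+\log|Z|)}.$$
Then $\psi\ge k/(4\log n)$, and maximality gives minimum degree at least $e(Z)/|Z|\ge k/4$. For $|S|\le|Z|/2$, applying maximality to $S$ and to its complement shows that at least $\psi|S|$ edges leave $S$. So $Z$ has conductance at least $1/(4\log n)$. By Cheeger's inequality, its normalized biadjacency matrix $N$ has second singular value at most $1-\gamma$.

Keep each node $v$ with probability $p_v=\deg_Z(v)/k$. Keep each edge $uv$ between kept nodes with probability $1/(16p_up_v)$. Every kept node has expected degree $d$. Given the kept nodes, the expected biadjacency matrix has entries $dN_{uv}/\sqrt{p_up_v}$. The argument for Lemma 4(b) bounds its second singular value by $(1-\gamma)d+O(\sqrt{d\log n})$. By the Chernoff and matrix Bernstein inequalities, the remaining errors in the degrees and in the norm are $O(\sqrt{d\log n})$. ∎

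**Lemma 6.** *Let $X$ be $(D,O(\ell^{-2}))$-expanding, and let $\log n/D\le\rho\le\ell^{-3}$. We are given pairs of distinct nodes of $Y$, whose nodes (the terminals) form a $\rho$-sparse multiset, and a $\rho$-sparse forbidden set. Then the pairs can be joined by paths of length $\ell$ or $\ell+1$ whose interiors are disjoint, lie in $X$, avoid terminals and forbidden nodes, and together are $O(\ell\rho)$-sparse.*

*Proof.* Add the terminals to $X$, using Lemma 4(a). After at least $t=\lfloor\ell/3\rfloor$ steps, the random walk on $Y[X]$ is at each node of the appropriate side with probability $\Theta(1/|X|)$.

For one pair, take a walk from the first terminal, of length $\ell$ or $\ell+1$ according to parity, conditioned to end at the second. If we omit $t$ consecutive steps, the law of the rest is at most a constant times the law of two independent walks from the terminals. For any two positions, we can omit $t$ steps before, between or after them. Hence the two positions coincide with probability $O(1/D)$. Likewise, an interior position lies in a given $\rho'$-sparse set with probability $O(\rho')$.

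Process the pairs in turn. As long as the used nodes are $O(\ell\rho)$-sparse, the walk is an admissible path with probability $1-O(\ell^2/D+\ell^2\rho)\ge1/2$. We condition on this event.

Fix $v\in V(Y)$ and $i\ge1$, and start an unconditioned walk at each terminal. By reversibility, the expected number of these walks that are at a neighbor of $v$ after $i$ steps is $O(\rho D)$. Indeed, $v$ has $O(D)$ neighbors in $X$, and a walk from each of them meets $O(\rho)$ terminals at step $i$ in expectation. So the conditional expectations of the paths' contributions to the neighborhood of $v$ have fixed upper bounds that sum to $O(\ell\rho D)$. Each path contributes at most $\ell$. The Chernoff bound for such sums maintains $O(\ell\rho)$-sparsity w.h.p. ∎

**Lemma 7.** *Let $X$ be $(D,\ell^{-4})$-expanding with $D\ge\ell^{30}$. Suppose that a nonempty $\ell^{-4}$-sparse set of ports in $X$ is divided into pairs. Give each port weight 1 and every other node of $X$ weight 2. If both sides have the same weight, then $X$ can be partitioned into paths joining the pairs.*

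*Proof.* Join all pairs but one, $(s,t)$, by Lemma 6, and delete these paths. A path whose ends weigh 1 has equal weight on both sides. So the remainder, again called $X$, is balanced and $(D,O(\ell^{-3}))$-expanding. Let its sides be $A$ and $B$. We need a Hamiltonian path from $s$ to $t$.

**Template.** Let $R$ contain each node of $X\setminus\{s,t\}$ with probability $p=\ell^{-5}$. Take a Beneš network [5] with at least $|R|$ inputs and outputs. It is a bounded-degree acyclic digraph with $O(|R|\log n)$ nodes, in which any $k$ inputs can be joined to any $k$ outputs by disjoint paths. Identify $R\cap A$ with inputs and $R\cap B$ with outputs, and delete the other inputs and outputs.

Represent each inner node $z$ by two unused random nodes $z^+\in A$ and $z^-\in B$. These form a set $I$ that is $O(p\log n)$-sparse w.h.p. The *template* has an edge $z^-z^+$ for every inner node and an edge $y^+z^-$ for every arc $yz$, where inputs and outputs represent themselves. If $R'\subseteq R$ has equally many nodes on both sides, the template has a perfect matching on $R'\cup I$.

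**Absorbers.** For each template edge $xy$, Lemma 6 gives two paths $x,a_1,\dots,a_{2k},y$ and $x,b_1,\dots,b_{2k},y$. Apply the lemma again to join $a_i$ to $b_{i+1}$ for $i<2k$, and write $\leadsto$ for these paths. The two paths
$$b_1b_2\leadsto a_1a_2\leadsto b_3b_4\leadsto\cdots\leadsto a_{2k-1}a_{2k},$$
$$b_1\,x\,a_1\leadsto b_2b_3\leadsto a_2a_3\leadsto\cdots\leadsto b_{2k}\,y\,a_{2k}$$
have the same ends, and their node sets differ exactly in $x$ and $y$.

In the same application of Lemma 6, chain the paths of the first kind into one path $Q$ starting at $s$. All these paths avoid $t$, and their interiors avoid $R\cup I$. The path $Q$ is $O(\ell^{-2})$-sparse. Using the template, $Q$ can absorb $R'\cup I$ for every balanced $R'\subseteq R$ without changing its ends.

**Covering the rest.** The set $X'=X\setminus(Q\cup R\cup I\cup\{t\})$ is $(D,O(\ell^{-2}))$-expanding. Its sides differ in size by $O(\sqrt{|X|\log n})$. Split each side randomly into $T=\ell^9$ layers, ordered $A_1,B_1,\dots,A_T,B_T$. Make all layers equal in size by setting aside a random $O(\ell^{-10})$ fraction of each. By Lemma 4, any two consecutive layers form a $(D/T,O(\ell^{-2}))$-expanding set.

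Such a pair of layers has a perfect matching. Otherwise Hall's theorem gives a set $S$ in one layer with $|N(S)|<|S|$. Since the degrees are nearly equal, the cut between $S\cup N(S)$ and its complement would have conductance $O(\ell^{-2})<\gamma/4$.

These matchings and the nodes set aside partition $X'$ into paths. Their ends are $O(1/T)$-sparse at scale $D$, and hence $O(\ell^{-4})$-sparse at scale $pD$. Apply Lemma 6 within $R$ to chain $Q$, these paths and $t$ into one path. It misses only $I$ and some $R'\subseteq R$. The set $R'$ is balanced because $X$, the path and $I$ are, so we can absorb $R'\cup I$. ∎

## 3 The First Pass

In this section, we describe the first pass and bound its space. The parameters are
$$L=7\lceil\log n\rceil,\quad \beta=\ell^6,\quad M=\ell^{12},\quad M^*=M+\beta+L,\quad \mu=\ell^{27},$$
$$K_2=\ell^{107},\quad K_1=4\mu K_2,\quad K=5\mu K_1,\quad f=\ell^{162},\quad d=\ell^{400}.$$

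### 3.1 The Stored Data

**Clusters and connections.** A *cluster* is a stored bipartite subgraph $Y$ in which $V(Y)$ is $(d,\ell^{-20})$-expanding. Clusters are edge-disjoint but may share nodes.

An *attachment* of a node $v$ to a cluster $Y$ specifies two neighbors of $v$, called its *handles*. The first handle lies in $Y$. The second lies in a designated cluster of the same group, as defined below. All handles of all attachments of $v$ are distinct.

Each $v\in V(Y)$ has an *ordinary* attachment to $Y$, whose handles are two of its neighbors in $Y$. We choose these so that each node serves at most three times in $Y$, by rounding the uniform fractional choice. The rule Link below creates further, *pendant* attachments.

Two attachments of a node $z$ to distinct clusters form a *connection* between these clusters. Its *center* is $z$, and its *star* consists of $z$ and the four handles.

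**Groups and ranks.** The *groups* are the maximal sets of clusters that are $K$-edge-connected by the connections among them. They partition the clusters and can only merge. A node *belongs* to a group if it is a node of one of its clusters.

A $t$-node multigraph with no nontrivial $K$-edge-connected subgraph has at most $K(t-1)$ edges, by induction on a smallest cut. Hence
$$\text{any $t$ groups have at most $K(t-1)$ connections between them.}\tag{1}$$

Each group has a rank. A new cluster starts as a group of rank 0 unless stated otherwise. Ranks change as follows.

- **(R1)** A merged group gets the largest rank of its constituents, plus one if that rank occurs at least twice.
- **(R2)** While a group has at least $f$ connections to other groups of at least its own rank, its rank increases by one.

Each node $v$ has a rank $r(v)$, initially 0. It is raised whenever necessary to be at least the rank of every group to which $v$ belongs. The node is *solitary* if it belongs to no group of rank $r(v)$.

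**Lists.** If $v$ belongs to $Z$, the clusters of $Z$ containing $v$ are partitioned into *lists*, exactly one of which is *active*. Each entry is *counted* or *uncounted*. We call $v$ *saturated* in $Z$ if one of these lists has at least $M$ counted entries. We call it *sturdy* in $Z$ if one has $M+\beta$.

**Registrations.** A group may be *registered* at a node $u$. It then comes with $3f$ stored neighbors of $u$ that belong to the group, called *witnesses*. Registration passes on to merged groups. The node $u$ keeps one witness set per registered group and one per pendant attachment.

### 3.2 The Algorithm

An arriving edge enters a buffer. We then repeatedly apply the first applicable rule below, updating groups and ranks after each step.

**Discard.** Remove an edge $uv$ from the buffer if

- **(D1)** $u$ and $v$ belong to a common group in which $v$ is saturated, or
- **(D2)** $v$ is sturdy in a group registered at $u$.

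**Link.** Suppose that two groups registered at $u$ have the same rank $r\ge r(u)$. Give $u$ a pendant attachment in each group, with two witnesses as handles, and set $r(u)=r+1$. Choose witnesses that have not been used as handles by $u$, nor in Link steps of this group at its current rank.

While a group keeps its rank, each Link step gives it a lasting connection to another group of at least that rank. By (R2), it takes part in at most $f$ such steps. So suitable witnesses exist.

**Register.** Suppose that $u$ has $3f$ buffer edges to nodes that are sturdy in a group $Z$ of rank at least $r(u)$. Register $Z$ at $u$, and move these edges from the buffer to the witness set.

**Extract.** Suppose that the buffer has more than $d^4n$ edges. Call an edge *internal* if its ends belong to a common group. We create a cluster $Y$ of one of three types and remove its edges from the buffer.

1. *Interior cluster.* If at least half the edges are internal, take a group $Z$ whose nodes span average degree at least $d^3$ in the buffer. Apply Lemma 5 there. All nodes of $Y$ get counted entries.

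Otherwise, take the most frequent pair $r\ge r'$ of endpoint ranks among the non-internal edges. Apply Lemma 5 to the edges with these ranks to obtain $Y$.

2. *Outlet.* Suppose that all but fewer than $2f^2$ of the rank-$r$ nodes of $Y$ belong to one group $Z$ of rank $r$. Then $r'<r$, since no edge of $Y$ is internal. Call the rank-$r$ side *high* and the other side *low*. Delete from $Y$ the high nodes that do not belong to $Z$ or are sturdy in $Z$. High nodes get counted entries, and low nodes get uncounted ones.

3. *Raising cluster.* In the remaining case, all nodes of $Y$ get uncounted entries. If $Y$ has at least $f^2$ solitary nodes of rank $r$, it starts with rank $r+1$.

In case 2, a low node loses at most $2f^2+3f$ neighbors, because Discard and Register do not apply. So $Y$ is a cluster by Lemma 4(a). In cases 1 and 2, $Y$ has more than $K$ connections to $Z$ and merges with it.

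**Maintaining the lists.** Counted entries are appended first, to the active lists in $Z$. When groups merge, each node keeps active only its active list from a highest-ranked constituent to which it previously belonged. Uncounted entries are appended last, to the active list in the group that now contains $Y$. A new list is created if there is none.

A list has at most $M+\beta$ counted entries. Interior clusters contain no node saturated in $Z$. Therefore *the last $\beta$ counted entries of a full list are outlets, and the node is on their high side.*

### 3.3 Analysis

We analyze the execution up to the first moment at which some rank reaches $L$. Lemma 9 shows that this moment never comes.

**Lemma 8.** *Each uncounted entry raises the rank of its node.*

*Proof.* For an outlet, the low nodes have rank $r'<r$ and join a group of rank at least $r$.

Now let $Y$ be a raising cluster, and suppose that its group ends the step with rank at most $r$. Then $Y$ has fewer than $f^2$ solitary nodes of rank $r$. By (R1), its group contains at most one old group of rank $r$. Since case 2 did not apply, at least $f^2$ nodes of $Y$ belong to other old groups of rank $r$. This contradicts (R2). ∎

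So a node has at most $L$ uncounted entries, and hence at most $L$ lists, each of length at most $M^*$. It also triggers at most $L$ Link steps. In total it has at most $\ell^{13}$ attachments. This justifies the choice of $Z$ in case 1.

**Lemma 9.** *All ranks stay below $L$.*

*Proof.* An *$r$-birth* is the appearance of a group of rank at least $r$ that contains no earlier such group. Distinct $r$-births are disjoint. Let $g_r$ be their number. Then $n^2\ge g_0\ge g_1\ge\cdots$.

First we count the connections that, after some update of the groups, join two distinct groups of rank at least $r$. When $t$ such groups merge, at most $K(t-1)$ of these connections become internal, by (1). Applying (1) also at the end, we find at most $Kg_r$ such connections in total.

For $r\ge1$, there are three kinds of $(r+1)$-births.

- A birth by (R1) contains two $r$-births. There are at most $g_r/2$ of these.
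- A birth by (R2) is incident to $f$ of the connections just counted. Each connection is incident to at most two such births, so there are at most $2Kg_r/f$ of them.
- A new cluster may start with rank $j+1>r$. It uses $f^2$ solitary nodes of rank $j$, whose ranks then increase. Each such node received rank $j$ in a Link step between groups of rank $j-1$. There are at most $fg_{j-1}\le fg_{r-1}$ such steps. Summing over $j$ gives at most $Lg_{r-1}/f$ births.

Thus $g_{r+1}\le0.55g_r+0.05g_{r-1}$, and induction gives $g_r\le n^2(3/4)^{r-1}$. In particular $g_{L-1}<1$. A node of rank $L$ would require a group of rank at least $L-1$. ∎

**Lemma 10.** *The first pass uses $\tilde O(n)$ space, and at its end the following hold.*

*(a) Every node lies in at most $\mu/2$ stars.*

*(b) Every cluster is on an inactive list for at most $fL$ of its nodes.*

*(c) At most $O(L^2)$ groups are registered at each node.*

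*(d) Every edge of $G$ is stored or satisfies (D1) or (D2).*

*Proof.* (a) A node is a handle at most three times per cluster for ordinary attachments. For pendant attachments, it is a handle at most once per cluster and rank. So it lies in $O(L\ell^{26})$ stars.

(b) A list in $Z$ becomes inactive only if $Z$ merges with a group of at least its rank to which the node already belonged. By (R2), fewer than $f$ nodes are affected in one step. By (R1), the rank of $Z$ then increases.

(c) Register is applied only when Link is not applicable. At that time, the registered groups of rank at least $r(u)$ have distinct ranks. While $r(u)$ is constant, the number of registered groups of lower rank does not increase. So the total grows by at most $L+1$ for each value of $r(u)$.

(d) Both conditions persist when groups merge, and discarded witness edges satisfy (D2).

The space bound follows from the buffer size, part (c) and the bound on attachments. ∎

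## 4 Units and Layouts

In this section, we turn the stored data into disjoint units and prepare their traversals. The stream is not read. All properties required of the random choices concern stored data only, so the algorithm can search for an outcome that has them.

### 4.1 Units

Contract each group, and call the maximal $K_1$-edge-connected sets of groups *families*. As in (1), the families can be ordered so that each has fewer than $2K_1$ connections to earlier ones. Declare a node *exceptional* for a family $\Phi$ if it has attachments both in $\Phi$ and in an earlier family.

Next we split $\Phi$, starting with a single part. Suppose that the groups of some part have a bipartition crossed by fewer than $K_2$ connections with non-exceptional centers. Then we split that part and declare these centers exceptional for $\Phi$. The final parts are the *units*.

**Lemma 11.** *Each family has at most $4K_1$ exceptional nodes.*

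*Proof.* With $p$ parts, there are at most $2K_1+pK_2$ exceptional nodes. If $p\ge2$, at least $pK_1/2$ connections join different parts, and all of them have exceptional centers. Hence $pK_1/2\le\mu(2K_1+pK_2)$, which gives $p\le8\mu$. ∎

A node with an attachment in $\Phi$ that is not exceptional for $\Phi$ has all its attachments in $\Phi$ within one unit. It is exceptional for every other family in which it has an attachment. The *residents* of a unit $U$ are the non-exceptional nodes that belong to a group of $U$. A connection within $U$ is *usable* if its center is not exceptional.

At most $4K_1\mu$ attachments in $\Phi$ have an exceptional handle. Give them new, mutually distinct, non-exceptional handles, chosen among their neighbors in the cluster or among their witnesses. There are at least $3f$ choices each time, so the handles of each node can be kept distinct. A pendant attachment moves, within its group, to a cluster containing its new first handle.

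Each node now lies in at most $\mu$ stars of usable connections. *The usable connections make the clusters of $U$ $K_2$-edge-connected.* For a cut that respects the groups, this is the stopping condition of the splitting. A cut that splits a group retains at least $K-4K_1\mu\ge K_2$ unchanged usable connections.

For the rest of this section, fix a unit $U$.

- A resident is *saturated* or *sturdy* if it is so in some group of $U$.
- Its *home list* is its active list in a highest-ranked group of $U$ to which it belongs.
- The *anchor list* of a saturated resident is a list in $U$ that shows it to be sturdy, if it is, and saturated otherwise. We take the home list if possible.
- The *anchor outlets* of a sturdy resident are the last $\beta$ counted entries of its anchor list.
- A node of $Y$ is *stray* for $Y$ if it is exceptional or $Y$ is not on its home list.

By Lemmas 10(b) and 11 and by (R2), each cluster has at most $fL+4K_1+f\le\ell^{163}$ stray nodes.

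### 4.2 Cores

Given an order of the clusters, call a low node of an outlet $Y$ *flexible* for $Y$ if it is not stray and either it is not sturdy or at least $\beta/2$ of its anchor outlets come after $Y$.

**Lemma 12.** *The clusters of $U$ can be ordered, with all outlets last, so that a $1-o(1)$ fraction of the low side of every outlet is flexible.*

*Proof.* Let $\mathcal F$ be the set of outlets not yet placed, and let $W=\sum_{Y\in\mathcal F}|V(Y)|$. Call a sturdy resident *bound* if more than $\beta/2$ of its anchor outlets are in $\mathcal F$. There are at most $2W/\beta$ bound nodes. Each is on the low side of at most $L$ outlets, by Lemma 8. So some $Y\in\mathcal F$ has at most $(2L/\beta)|V(Y)|$ bound low nodes. Place $Y$ after the rest of $\mathcal F$, and repeat. ∎

Fix this order, and set
$$D=d/M^*,\qquad \xi=L/M,\qquad \eta=\ell^{-5},\qquad q=\ell^{-52}.$$
Sparsity is measured at scale $D$ from now on.

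Each resident $v$ independently makes two choices. First, every outlet for which $v$ is flexible *claims* $v$ with probability $\eta/M^*$, and these events are mutually exclusive. Second, $v$ picks a uniform index in $\{1,\dots,M^*\}$. If $v$ is unclaimed and its home list has an entry $Y$ at that index, then $v$ joins the *core* $C_Y$.

The cores are disjoint. A node is claimed with probability at most $L\eta/M^*\le\xi$. So $C_Y$ differs from a $1/M^*$-sample of $V(Y)$ by an $O(\xi)$-sparse set. By Lemma 4, it is $(D,O(\xi))$-expanding w.h.p.

Write $N=|V(Y)|/(2M^*)$. By double counting, each side of $C_Y$ has $(1\pm O(\xi))N$ nodes, and a $\rho$-sparse set has $O(\rho N)$ nodes.

### 4.3 Rooms and Pieces

A *layout* consists of disjoint *rooms* $X_Y\subseteq V(Y)$, one for each cluster, and disjoint nontrivial paths called *pieces*. The ends of a piece lie in rooms and are called *ports*. Its interior nodes lie in no room.

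Weigh the nodes of a room as in Lemma 7, and let $\delta(Y)$ be the weight of one fixed side minus that of the other. The parity of $\delta(Y)$ is that of the number of ports in $X_Y$. Hence an even number of rooms have odd $\delta$.

**Sampling.** Form disjoint sets $S_1,S_2$ by putting each resident in each set with probability $q$. W.h.p. the following holds.

> **(S)** Every resident, and every node at which a group of $U$ is registered, has a neighbor in $S_1$ and a neighbor in $S_2$.

Indeed, each such node has at least $3f-4K_1$ stored neighbors that are residents.

Sample each usable connection with probability $q$. *Keep* it if its star avoids $S_1\cup S_2$ and all other sampled stars. Each connection is kept with probability at least $q/2$. Among any $c$ connections, there are $\Omega(c/\mu^2)$ for which these events are independent. A cut of size $c\ge K_2$ therefore keeps fewer than 32 connections with probability $\exp(-\Omega(\ell c/K_2))$. There are $n^{O(c/K_2)}$ cuts of size at most $c$ [14]. So w.h.p. the kept connections are 32-edge-connected.

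They therefore contain 16 edge-disjoint spanning trees [18]. Any two of these trees contain a spanning closed trail [13]: add to the first tree the edges of the second that make all degrees even. We obtain eight edge-disjoint spanning closed trails, each starting at a fixed *root* cluster. The trails are empty if $U$ has only one cluster.

For a connection between $Y$ and $Y'$, write $z$ for its center, $a$ and $c$ for the handles of the attachment to $Y$, and $b$ for the first handle of the attachment to $Y'$.

**Trails 1 and 2: final paths.** For $i=1,2$, we build a piece $F_i\supseteq S_i$ that follows trail $i$. It crosses each connection along $a,z,b$ or the reverse. Inside a cluster, it travels from the arrival handle to the departure handle. Assign each node of $S_i$ to a cluster on its home list, and let $F_i$ pass through the assigned nodes during one visit to that cluster. Both ends of $F_i$ lie in the root cluster.

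In each cluster, the nodes of sampled stars and of $S_1\cup S_2$ are $O(q\mu M^*)$-sparse w.h.p. Lemma 6 supplies all the required paths inside the cores, avoiding these nodes. The core nodes that they use are $O(\xi)$-sparse.

**Trail 3: connectivity.** Each connection on this trail gives the piece $a,z,b$.

**Trails 4 to 8: switches.** Each connection on these trails gives a *switch*. The handles $a,b,c$ go to the rooms of their clusters, and the piece is either $c,z,a$ or $c,z,b$. *Flipping* the switch exchanges these two pieces. This changes $\delta(Y)$ and $\delta(Y')$ by $\pm1$ each, and both signs depend on the initial position.

Choose the initial positions successively along each trail, so that flipping two consecutive switches has zero net effect on the room between them. Flipping a segment of the trail then affects only its two end rooms. Each of these trails can therefore be used once, for either of the following tasks.

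- **(T1)** Change $\delta$ by $\pm1$ in every room where it is odd, and nowhere else. To do so, choose one occurrence of each such room on the trail, pair consecutive occurrences, and flip the segments between paired ones.
- **(T2)** Change $\delta$ of a given non-root room by a prescribed sign, affecting only that room and the root. To do so, flip the part of the trail before an occurrence of the room, or the part after it. These have opposite effects on the room.

Call the nodes on pieces and the handles $a,b,c$ of switches *committed*. The room $X_Y$ initially consists of the uncommitted nodes that are in $C_Y$ or claimed by $Y$, together with the ports and switch handles placed in $Y$.

### 4.4 Balancing the Rooms

Each saturated resident that is in no room and on no piece now joins the room of a uniformly random cluster on its anchor list. We call it an *extra*.

Next, independently *mark* each uncommitted node of each core $C_Y$:

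- with probability $20\eta$, if it is not sturdy or is flexible for $Y$;
- with probability $\xi\log n$, if it is sturdy and $Y$ is not an outlet.

Other nodes are not marked. Each marked sturdy node picks a random *destination* among its anchor outlets that come after $Y$.

Use trail 4 for (T1), so that every $\delta(Y)$ is even. Then process the clusters in order. While $\delta(Y)\ne0$ and the heavier side of $X_Y$ has a marked sturdy node, move that node to the room of its destination. Afterwards, choose $|\delta(Y)|$ marked nodes on the heavier side as *candidates*.

Each move decreases $|\delta(Y)|$ by 2 and affects only a later room. The next lemma therefore shows that the candidates exist and that *no candidate is sturdy*.

**Lemma 13.** *W.h.p., when the turn of $Y$ begins, the heavier side of $X_Y$ has at least $|\delta(Y)|$ marked nodes. Moreover, each room always differs from its core by an $O(\eta)$-sparse set, and its ports and marked nodes are $O(\eta)$-sparse.*

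*Proof.* We use Chernoff bounds, whose additive $O(\log n)$ terms are negligible compared with $\xi D$. Fix a side of $Y$. Let $xM^*$ be the number of its non-stray nodes that are non-sturdy or flexible for $Y$.

*Marked nodes.* This side has at least $10\eta x-O(\xi N)$ marked nodes. If $Y$ is not an outlet, it has at least $(N-x)\xi\log n/2-O(\xi N)$ more.

*Claims and extras.* A non-stray node becomes an extra of $Y$ only if its anchor list is its home list. This happens with probability at most $(\beta+L)/(M^*M)\le\eta/M^*$. If the node is sturdy, the probability is at most $L/(M^*M)=\xi/M^*$. So claimed nodes and non-sturdy extras add weight at most $8\eta x+O(\xi N)$ to this side.

Sturdy extras, stray nodes, committed nodes and the imbalance of the core together change $\delta(Y)$ by $O(\xi N)$.

*Non-outlets.* Nothing is moved into these rooms. If the chosen side is the heavier one, then $|\delta(Y)|\le8\eta x+O(\xi N)$. This is less than the number of its marked nodes, since $\eta\ge\xi\log n$.

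*Outlets.* Nodes moved into $X_Y$ arrive on the high side. A given node is marked in a non-outlet and picks destination $Y$ with probability at most $\xi\log n/\beta$. It is marked in an outlet and picks $Y$ with probability at most $(L/M^*)\cdot20\eta\cdot(2/\beta)$. Both probabilities are $o(\eta/M^*)$, so there are $o(\eta N)$ arrivals.

If the low side is heavier, then $x\ge N/2$ by Lemma 12. Hence $|\delta(Y)|\le8\eta x+O(\xi N)$ is less than the number of marked nodes.

If the high side is heavier, note that the low side contains at least $\eta N/4$ claimed nodes. These outweigh the arrivals and all $O(\xi N)$ terms. Hence $|\delta(Y)|\le8\eta x-\Omega(\eta N)$, which again suffices.

Finally, the same probability bounds applied to the neighborhood of each node of $Y$ give the sparsity claims. ∎

Designate two uncommitted, unmarked nodes on each side of the root room as *spare*. A resident that is in no room and on no piece is *free*. Free residents are not saturated.

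## 5 The Second Pass

In this section, we finish the algorithm and prove its correctness.

### 5.1 Collecting and Matching

A unit is *relevant* to a node $u$ if it contains a group to which $u$ belongs or that is registered at $u$. Each node has polylogarithmically many relevant units. For each such unit $U$, we store

- all edges from $u$ to the spare nodes of $U$ and to the exceptional nodes of its family;
- the edge from $u$ to its last neighbor on $F_1$, and likewise for $F_2$.

At the same time, we run a greedy procedure in each unit. Initially, all candidates are *unmatched*.

- An edge between two unmatched candidates becomes a piece, and both become matched.
- Suppose that an edge joins a free resident $u$ to an unmatched candidate $y$. If $u$ holds an edge to another unmatched candidate $y'$, then $y',u,y$ becomes a piece. Both candidates become matched, and $u$ is no longer free. Otherwise, $u$ holds $uy$ in place of its previously held edge.

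At the end, no two unmatched candidates of a unit are adjacent. Every edge between a free resident and an unmatched candidate of its unit is held.

A matched candidate becomes a port, which decreases $|\delta|$ by one. So $|\delta(Y)|$ always equals the number of unmatched candidates in $X_Y$, and they lie on the heavier side.

After the pass, use trail 5 for (T1). This changes only odd values, so the heavier side of a room cannot switch. Then remove $|\delta(Y)|/2$ unmatched candidates from each room. Now **every $\delta(Y)$ is zero**.

The *body* of $U$ is the union of its rooms and pieces. By Section 4.1, the bodies of different units are disjoint. Let $H$ be the graph of all edges stored at the end of the two passes, including the held edges and the pieces. It has $\tilde O(n)$ edges.

**Lemma 14.** *Every edge of $G$ outside $H$ can be written as $ux$, where $x$ is a non-spare node in the body of a unit $U$, and $u$ is joined in $H$ to its last neighbor on each of the final paths $F_1,F_2$ of $U$.*

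*Proof.* By Lemma 10(d), the edge $uv$ satisfies (D1) or (D2) for some group. Let $U$ be the unit containing that group.

Under (D2), $U$ is relevant to $u$. Since the edge is not stored, $v$ is neither exceptional nor spare. So $v$ is a sturdy resident. It was placed in a room or on a piece and is not a candidate, so it lies in the body. Take $x=v$ and use (S).

Under (D1), $U$ is relevant to both ends. So both are non-spare residents. If one of them is in the body, take it as $x$ and use (S) for the other.

Otherwise, the saturated end is a removed unmatched candidate. The other end is an unmatched candidate or a free resident. The first case is impossible, and in the second the edge is held. ∎

### 5.2 Traversing a Unit

**Lemma 15.** *For each node $v$ in the body of a unit, $H$ contains a path that starts at $v$, consists of the body except for at most one spare node, and ends with $F_1$ or $F_2$.*

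*Proof.* Choose $i$ with $v\notin F_i$. Add a virtual edge from the last node of $F_i$ to $v$. That last node leaves its room, which changes one value of $\delta$ by one. We extend $F_i$ along the virtual edge to a new piece, as follows.

- If $v$ is on no piece, the new piece ends at $v$, which becomes a port.
- If $v$ is an end of a piece, the new piece continues along that piece, and $v$ leaves its room.
- Otherwise, $v=p_j$ is interior to a piece $p_0,\dots,p_k$. Centers on a piece are at distance at least three, so we may orient the piece so that $p_{j-1}$ is a resident. The new piece continues with $p_j,\dots,p_k$. If $j=1$, then $p_0$ stops being a port. If $j>1$, then $p_0,\dots,p_{j-1}$ remains a piece, and $p_{j-1}$ joins the room of a cluster containing it as a port.

In each case, one more value of $\delta$ changes by one.

At least two of trails 6, 7 and 8 have no star containing $v$. Use them for (T2), to move both errors to the root. All other rooms then have $\delta=0$. The root has $|\delta|\le2$, and this value is even because an even number of rooms have odd $\delta$. If it is nonzero, remove a spare node other than $v$ from the heavier side.

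Consider the multigraph whose nodes are the rooms and whose edges are the pieces. All its degrees are even. It is connected, since trail 3 is closed and has lost at most one piece. An Euler tour of it pairs the ports in each room.

By Lemmas 4(a) and 13, each room is $(D,O(\ell^{-5}))$-expanding and its ports are $O(\ell^{-5})$-sparse. Lemma 7 therefore partitions each room into paths joining its pairs. Together with the pieces, these form a single cycle. Deleting the virtual edge gives the required path. ∎

### 5.3 Proofs of the Main Results

*Proof of Theorems 1 and 2.* The summary consists of $H$ and the layouts. Nothing above assumed that $G$ is connected. By Lemmas 14 and 15, $H$ has the same components as $G$.

Run a depth-first search of $H\cup G'$ from the given root. Whenever it first reaches the body of a unit, let it follow the path from Lemma 15. This is a legal continuation, because the whole body is still unvisited. In the resulting tree, every edge of $H\cup G'$ joins an ancestor and a descendant.

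Any other edge has the form $ux$ of Lemma 14. Suppose that the traversal of the unit ended with $F_i$, and let $y$ be the last neighbor of $u$ on $F_i$. Then $x$ equals $y$ or precedes it in the traversal, so $x$ is an ancestor of $y$.

Since $uy\in H$, the node $u$ is a descendant or an ancestor of $y$. In the first case, $u$ is a descendant of $x$. In the second, both $u$ and $x$ lie on the path from the root to $y$. So the tree is a DFS tree of $G\cup G'$. ∎

*Proof of Corollary 3.* The upper bound is Theorem 1. For the lower bound, add a universal root to the input graph $G$ and compute a DFS tree. Deleting the root leaves a DFS forest of $G$. Its non-leaf nodes form a vertex cover $C$, as observed by Savage [20].

Joining each node of $C$ to one of its children gives disjoint paths with $|C|$ edges in total. These contain a matching of size at least $|C|/2$, which is a 2-approximate maximum matching of $G$. The lower bound of [2] applies. ∎

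## 6 Conclusion

We showed that two semi-streaming passes suffice to compute a DFS tree in the insertion-only model, even deterministically. We did not decide whether one pass suffices. The best one-pass space bound we know of remains the $O(n^{3/2}\log n)$ bits of [9]. Our second pass depends on the final paths and the imbalances, which are known only after the whole stream has been read. Theorem 2 shows that a superlinear one-pass lower bound, if one holds, needs more than a two-party one-way reduction.

It also remains to find a version with a small polylogarithmic factor and near-linear running time, and to determine the pass complexity in the turnstile model.
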